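\documentclass[12pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsubsection]{\bf Theorem}
\newtheorem{prop}[subsubsection]{\bf Proposition}
\newtheorem{lem}[subsubsection]{\bf Lemma}
\newtheorem{cor}[subsubsection]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{\bf Definition}
\newtheorem{rem}[subsubsection]{\bf Remark}
\newtheorem{exam}[subsubsection]{\bf Example}
\newtheorem{const}[subsubsection]{\bf Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathbb G}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\bK}{\mathbf K}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
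\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title{The stable homology of modular envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modular envelope of a cyclic operad is an algebraic left Kan extension along a morphism of internal algebra classifiers. Its derived form produces moduli spaces of every genus from data of genus zero. In this article we determine the homology of these spaces in large genus, for a class of operads defined by a condition in genus zero. Let $P$ be a cyclic operad of connected spaces whose space of constants is contractible, and suppose that each homology group of $P$ is a polynomial functor of the set of inputs. We prove that the derived modular envelope of $P$ satisfies homological stability in the genus and in the number of legs, with an explicit range, and that its stable integral homology is that of $Q_0(B(P)_+)$. Here $B(P)$ is the realisation of the semi-simplicial space formed by the operations of $P$. For the framed little $n$-discs, $n\geq 2$, the answer is $Q_0(BSO(n+1)_+)$, and the case $n=2$ is the stable homology of the handlebody groups.
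\end{abstract}
\maketitle

\section{Introduction}

Several moduli spaces of low-dimensional topology are freely generated by their parts of genus zero. The construction which expresses this is the modular envelope, the left adjoint to the forgetful functor from modular operads \cite{GK} to cyclic operads. Weber \cite{Weber} showed that it is an algebraic left Kan extension along the morphism of internal algebra classifiers $\mathbf S^{\mathsf{CycOp}}\to\mathbf S^{\mathsf{ModOp}}$. Because this morphism is exact, each component of the envelope is a colimit over a category of graphs. Taking homotopy colimits instead, as in \cite{BB,Costello,Giansiracusa}, one obtains from a cyclic operad $P$ of spaces its derived modular envelope. This consists of spaces $M_P(g,S)$ indexed by a genus $g$ and a finite set $S$ of legs. The associative operad gives moduli spaces of surfaces with boundary \cite{Costello}, the commutative operad gives classifying spaces of automorphism groups of free groups \cite{CV,Hatcher}, and the framed little 2-discs give classifying spaces of handlebody groups \cite{Giansiracusa}.

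The Kan extension formula says what these spaces are, but one wants to know their homology. In large genus this has been understood one operad at a time, through the geometry of the example. For surfaces one has the theorems of Harer \cite{Harer} and of Madsen and Weiss \cite{MW}. For free groups one has those of Hatcher and Vogtmann \cite{HV} and of Galatius \cite{Galatius}, extended to graphs in a background space by Randal-Williams \cite{RW-twisted}. For handlebodies stability is due to Hatcher and Wahl \cite{HW}, and the stable homology was announced by Hatcher \cite{Hatcher-talk}. It is natural to ask which property of a cyclic operad is responsible for such theorems, and how the stable homology can be read off from the operad.

We answer this for cyclic operads $P$ whose spaces of operations are connected and whose space of constants is contractible. A sufficient property is that each homology group of $P$ be a polynomial functor of the set of inputs. When the groups are finitely generated, this is representation stability in the form given by Church, Ellenberg and Farb \cite{CEF}. Our main result, Theorem \ref{thm:main}, says that then
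\[ H_i(M_P(g,S);\Z)\;\cong\;H_i(Q_0(B(P)_+);\Z) \]
for all non-empty $S$ and all $g$ beyond an explicit bound depending on $i$. Here $Q_0$ is the base point component of $Q=\Omega^\infty\Sigma^\infty$, and the space $B(P)$ has a $k$-simplex for each operation with $k+1$ legs, the faces being given by substituting the constant. Thus representation stability in genus zero implies both a Harer theorem and a Madsen--Weiss theorem for the envelope. The hypothesis holds for the framed little $n$-discs for all $n\geq2$, where $B(P)\simeq BSO(n+1)$. Example \ref{exam:counter} shows that it cannot be dropped.

The method is to resolve $P$ by free cyclic operads. The envelope of a free operad is a set of graphs. The complexes of discs or spheres in the geometric proofs of stability then become independence complexes of matroids, and scanning is replaced by an argument about the lattice of connected subgraphs of a graph. Free operads do not themselves satisfy stability. Polynomiality enters afterwards, through a calculation with cross-effects in which a leg is slid along a new edge.

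Several ingredients come from earlier work. The spectral sequence argument follows the pattern of \cite{HV,HW,RW-res}, and the passage to a cobordism category with positive boundary is Tillmann's \cite{Tillmann,GMTW}. That the nerve of such a category is degreewise a free $E_\infty$-space is the point of view of Barkan and Steinebrunner \cite{BS}. We also recall an announcement by these authors of a computation of classifying spaces of graph cobordism categories through modular $\infty$-operads, with applications to free groups and handlebodies. Theorem \ref{thm:spectrum} may overlap with that work, and we claim no priority for the handlebody case. We know of no earlier stability theorem for the envelopes of general cyclic operads. Two limits of our result should be stated. We use Galatius's theorem rather than reprove it. Moreover the associative operad is not connected, so the theorems on surfaces are not special cases.

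{\bf Organisation of this article}. Section \ref{sec:env} recalls the derived modular envelope and the operations on its homology. In Section \ref{sec:main} we formulate Theorem \ref{thm:main} and give examples, and a reader who wants only the results can stop there. Stability is proved in Section \ref{sec:stab}. The stable homology is computed in Section \ref{sec:stable}.

\section{Modular envelopes}
\label{sec:env}

In this section we describe the derived modular envelope in two ways, by a free resolution and as a homotopy colimit, and we define the cross-effects of its homology. Spaces are simplicial sets, and homology has integer coefficients unless stated otherwise.

\subsection{Free resolutions}
A \emph{cyclic operad} $P$ has a space $P(S)$ for each non-empty finite set $S$ of \emph{legs}, functorial in bijections. It has compositions $P(S\sqcup\{a\})\times P(T\sqcup\{b\})\to P(S\sqcup T)$ for $S\sqcup T\neq\emptyset$, and a symmetric identity with two legs, subject to the usual axioms. We write $P(n)$ when $S$ has $n$ elements, so $P(1)$ is the space of constants. We call $P$ \emph{connected} when every $P(S)$ is connected, and \emph{reduced} when $P(1)$ is contractible. The terminal cyclic operad is denoted $\Com$.

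Our graphs are finite, and may have loops and multiple edges. An edge is \emph{inner} when both its ends are at vertices, and the free ends of the other edges are the legs. A component may be a \emph{strand}, that is, an edge with two free ends. The set of half-edges at a vertex $v$ is denoted $H_v$, and the \emph{genus} of a connected graph is its first Betti number.

Let $X$ be a set of generators, each $x\in X$ having a non-empty finite set $L_x$ of legs. An \emph{$X$-graph} is a graph in which each vertex $v$ has a label $x\in X$ and a bijection $H_v\cong L_x$. If each component of an $X$-graph has a leg, then any automorphism fixing the legs is the identity. We say that such graphs are \emph{rigid}, and identify them with their isomorphism classes. The free cyclic operad $F(X)$ consists of the $X$-trees, and its modular envelope consists of the connected $X$-graphs. A morphism $F(X)\to F(X')$ acts on graphs by substituting a tree, possibly a strand, for each vertex.

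Let $P$ be a cyclic operad with a chosen vertex $u\in P(1)$. We call $P$ \emph{resolved} when in each simplicial degree $m$ one has $P_m=F(X_m\sqcup\{u\})$. Cyclic operads of sets with a chosen constant are monadic over sequences of sets. The diagonal of the associated cotriple resolution is thus a resolved operad with a weak equivalence to $P$, and it is functorial in $P$.

\begin{defn}
For $P$ resolved, $g\geq 0$ and $S\neq\emptyset$, the space $M_P(g,S)$ has as $m$-simplices the connected $(X_m\sqcup\{u\})$-graphs of genus $g$ with legs $S$. The \emph{derived modular envelope} of a general $P$ is obtained by applying this to its resolution.
\end{defn}

In the proofs $P$ is always taken to be resolved, and we write $M$ for $M_P$. Note that $M(0,S)=P(S)$.

\subsection{The envelope as a homotopy colimit}
We use a subcategory of the comma category which computes the Kan extension of \cite{Weber}.

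\begin{const}
An object of $\G(g,S)$ is a connected graph $G$ of genus $g$ with legs $S$ and non-empty vertex set $V(G)$. Let $n$ assign a natural number to each inner edge of $G$, in such a way that the edges with $n(e)=0$ form a forest. Denote by $G_n$ the result of replacing each inner edge $e$ by a path of $n(e)$ edges. A morphism $G\to G'$ consists of such an $n$ and an isomorphism $G_n\cong G'$ fixing the legs, and morphisms compose by substituting paths. Thus a morphism collapses a forest and subdivides the remaining inner edges.
\end{const}

A cyclic operad $P$ gives a functor $G\mapsto\prod_{v}P(H_v)$ on $\G(g,S)$, in which collapses act by composition and subdivisions insert identities. The vertex set $V$ is also a functor, and $\G(g,S\sqcup T)$ is the category of elements of $V^T$.

\begin{prop}\label{prop:hocolim}
For $P$ resolved, substitution of trees into vertices gives a weak equivalence
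\[ \hocolim_{G\in\G(g,S)}\ \prod_{v\in V(G)}P(H_v)\longrightarrow M_P(g,S). \]
\end{prop}
\begin{proof}
It suffices to work in one simplicial degree. The source is then the nerve of the category of graphs $G$ with vertices labelled by trees, and the target is a set. We show that the fibre over a graph $\Gamma$ has an initial object.

Since $\Gamma$ is rigid, an object of the fibre amounts to placing a number $n(e)$ of cuts on each edge $e$ of $\Gamma$, inner or not, so that the pieces are trees. The cuts are the inner edges of $G$ and the pieces are the labels. Let $G^0$ be the object with one cut on each edge. A morphism from $G^0$ to $G$ in the fibre must replace the cut on $e$ by the path formed by the cuts of $G$ on $e$, and this prescription does define a morphism. So $G^0$ is initial.
\end{proof}

\begin{rem}
Proposition \ref{prop:hocolim} shows that $M_P$ is a homotopy invariant of $P$. It remains true if one allows only collapses as morphisms, as in \cite{Giansiracusa}. Indeed the fibre over $\Gamma$ is then opfibred over the poset of forests of uncut inner edges, which has a least element. Its fibres are products of opposites of the category of finite ordinals, or of non-empty finite ordinals, and monotone injections, and these are contractible.
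\end{rem}

\subsection{Cross-effects}
\label{ssec:cross}
Let $P$ be connected, and choose a vertex $\mu\in P(3)$. Every set of legs in this section and in Section \ref{sec:stab} contains a \emph{base leg} $0$. We use the following maps between the spaces $M(g,S)$:
\begin{enumerate}
\item $\kappa_t$ \emph{caps} the leg $t$ by grafting $u$ on it;
\item $\delta_t^a$ grafts $\mu$ on the leg $t$, and names the two new legs $t$ and $a$;
\item $\iota_a=\delta_0^a$ inserts a leg $a$ next to the base leg;
\item $\gamma_{ab}$ glues the legs $a$ and $b$, raising the genus by one;
\item $\sigma=\gamma_{ab}\iota_b\iota_a:M(g,S)\to M(g+1,S)$ is the \emph{stabilisation map}.
\end{enumerate}
Operations on disjoint sets of legs commute. Since $P$ is connected, the homotopy class of a map which attaches a fixed tree depends only on the legs along which it is attached and on the names of its remaining legs. So on homology the $\iota_a$ commute with each other, $\kappa_a\delta^a_t=1$, and $\kappa_t\delta_t^a$ renames $t$ as $a$.

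\begin{defn}
For a finite set $T$, the \emph{cross-effect} $\cre_TH_i(g,S)$ is the subgroup of $H_i(M(g,S\sqcup T))$ on which $\kappa_t$ vanishes for all $t\in T$.
\end{defn}

The operators $\iota_t\kappa_t$ are commuting idempotents on homology. Hence $\cre_T$ is the image of $\pi_T=\prod_{t\in T}(1-\iota_t\kappa_t)$, and inserting the missing legs gives an isomorphism
\begin{equation}\label{eq:split}
\bigoplus_{U\subseteq A}\cre_{T\sqcup U}H_i(g,S)\;\cong\;\cre_TH_i(g,S\sqcup A).
\end{equation}
Taking fibres one direction at a time, it follows that $\cre_TH_*(g,S)$ is the homology of the total homotopy fibre of the cube of chain complexes $C_*M(g,S\sqcup A)$, $A\subseteq T$, whose maps are cappings.

\section{The Main Theorem and applications}
\label{sec:main}

Both the hypothesis of the main theorem and the space which appears in its conclusion are defined in genus zero. We give these definitions and the statement in Section \ref{ssec:formulate}, and work out examples in Section \ref{ssec:examples}.

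\subsection{Formulating the main theorem}
\label{ssec:formulate}

\begin{defn}
A connected cyclic operad $P$ has \emph{polynomial homology} when for each $i$ there is a number $d(i)$ such that
\[ \bigcap_{t\in T}\ker\Big(\kappa_t:H_i(P(\{0\}\sqcup T))\to H_i(P(\{0\}\sqcup T\setminus\{t\}))\Big)=0\qquad\text{whenever }|T|>d(i). \]
Such a function $d:\N\to\N$ is a \emph{degree bound} when moreover $d(i)\geq i$ and $d(i+j)\geq d(i)+d(j)$.
\end{defn}

Since $P$ is connected one can take $d(0)=0$, and then enlarge the other values successively to obtain a degree bound. By \eqref{eq:split}, the condition says that the FI-module $T\mapsto H_i(P(\{0\}\sqcup T))$ is generated in degrees at most $d(i)$, in the sense of \cite{CEF}.

\begin{defn}
The space $B(P)$ is the realisation of the semi-simplicial space $[k]\mapsto P(\{0,\dots,k\})$, whose $j$-th face map caps the leg $j$ and renumbers the others.
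\end{defn}

\begin{thm}\label{thm:main}
Let $P$ be a reduced connected cyclic operad with polynomial homology and degree bound $d$, and let $S$ be a non-empty finite set.
\begin{enumerate}
\item\label{main:poly} For every $g$, one has $\cre_TH_i(g,S)=0$ whenever $|T|>d(i)$.
\item\label{main:legs} Capping $H_i(M_P(g,S\sqcup\{t\}))\to H_i(M_P(g,S))$ is bijective for $g\geq d(i)+i$.
\item\label{main:genus} Stabilisation $H_i(M_P(g,S))\to H_i(M_P(g+1,S))$ is surjective for $g\geq d(i)+i$ and bijective for $g>d(i)+i$.
\item\label{main:stable} There is an integral homology equivalence
\[ \hocolim_{g\to\infty}M_P(g,S)\longrightarrow Q_0(B(P)_+). \]
\end{enumerate}
\end{thm}

The first three parts are proved in Section \ref{sec:stab}, and the last in Section \ref{ssec:final}. From the rational homology of $Q$ one obtains

\begin{cor}
In the context of Theorem \ref{thm:main}, and in degrees $i$ with $d(i)+i<g$, the rational homology of $M_P(g,S)$ is the free graded commutative algebra on $\widetilde H_*(B(P);\mathbb Q)$.
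\end{cor}

\subsection{Examples}
\label{ssec:examples}

\begin{exam}\label{exam:com}
For $P=\Com$, taking fundamental groups of graphs gives $M(g,\{0\})\simeq B\Aut(F_g)$, by the contractibility of outer space and its based version \cite{CV,Hatcher}. Here $d(i)=i$ and $B(P)$ is contractible. Theorem \ref{thm:main}(\ref{main:genus}) gives stability for $H_i(\Aut(F_g))$ in the range $g>2i$.

More generally let $K$ be a connected simplicial group, and put $P(S)=K\backslash K^S$. Composition translates the two glued coordinates to the unit and then discards them. Then $P(\{0\}\sqcup T)=K^T$ has cross-effects $\widetilde H_*(K^{\wedge T})$, so again $d(i)=i$, and $B(P)\simeq BK$. The stable homology is that of $Q_0(BK_+)$, in agreement with the result of \cite{RW-twisted} on graphs mapping to a simply connected space.
\end{exam}

The framed little $n$-discs operad has the following cyclic model $\mathsf{fE}_n$, due to Budney \cite{Budney}. Let $G_n\simeq SO(n+1)$ be the group of orientation preserving M\"obius transformations of $S^n$. Let $C(S)\subseteq G_n^S$ consist of the families under which the images of a fixed hemisphere have disjoint interiors. Then $\mathsf{fE}_n(S)$ is the singular complex of $G_n\backslash C(S)$.

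\begin{cor}\label{cor:discs}
Let $n\geq2$ and $S\neq\emptyset$. Then
\[ H_i(M_{\mathsf{fE}_n}(g,S))\cong H_i(Q_0(BSO(n+1)_+)) \]
for $g>2i$ if $n\geq3$, and for $g>3i$ if $n=2$.
\end{cor}
\begin{proof}
One has $\mathsf{fE}_n(\{0\}\sqcup T)\simeq\Conf_T(\mathbb R^n)\times SO(n)^T$, with capping given by forgetting. So $\mathsf{fE}_n$ is reduced and connected. The cohomology of $\Conf_T(\mathbb R^n)$ is free, and is generated as a ring by classes of degree $n-1$ which each involve two points. Its cross-effect for a set $T_1$ thus lies in degrees at least $(n-1)|T_1|/2$. That of the powers of $SO(n)$ for a set $T_2$ lies in degrees at least $|T_2|$. The cross-effect of the product is the sum of the tensor products of these over $T_1\cup T_2=T$. So one can take $d(i)=i$ for $n\geq3$, and $d(i)=2i$ for $n=2$.

The projections $C(S)\to G_n\backslash C(S)$ are principal bundles, so $B(\mathsf{fE}_n)$ is the homotopy quotient by $G_n$ of the realisation of $[k]\mapsto C([k])$. Taking centres and frames gives a degreewise equivalence to the semi-simplicial space of tuples of framed points of $S^n$ with distinct positions. This is a topological flag complex in which any finite set of vertices has a common neighbour, and so its realisation is weakly contractible \cite[Theorem 6.2]{GRW}. Hence $B(\mathsf{fE}_n)\simeq BG_n\simeq BSO(n+1)$.
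\end{proof}

\begin{exam}
By Giansiracusa's theorem \cite{Giansiracusa}, $M_{\mathsf{fE}_2}(g,S)$ is the classifying space of the mapping class group of a genus $g$ handlebody with $|S|$ marked discs in its boundary. So Corollary \ref{cor:discs} identifies the stable homology of these groups with that of $Q_0(BSO(3)_+)$, as announced in \cite{Hatcher-talk}. Their stable rational cohomology is polynomial on one generator in each positive degree divisible by four. For this operad the range of \cite{HW} is better than ours.
\end{exam}

\begin{exam}\label{exam:counter}
Stability can fail for reduced connected operads. Let $A(S)$ be the free abelian group on the unordered partitions of $S$ into two non-empty blocks. Define $A(S\sqcup\{a\})\oplus A(T\sqcup\{b\})\to A(S\sqcup T)$ by replacing $a$ by $T$, or $b$ by $S$, a partition which acquires an empty block being sent to zero. The classifying spaces $P(S)=BA(S)$ form a reduced connected cyclic operad.

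For $G\in\G(g,\{0\})$, a partition of $H_v$ tells us how to expand $v$ into an edge. If this edge separates the leg from a subgraph of genus $h\geq1$, send the partition to the $h$-th basis vector of $\Z^g$, and otherwise send it to zero. This is compatible with collapses and subdivisions, so by Proposition \ref{prop:hocolim} it gives a map $M(g,\{0\})\to B\Z^g$. The graph with one vertex shows that this map is surjective on $H_1$. Thus $H_1(M(g,\{0\}))$ has rank at least $g$.
\end{exam}

\section{Homological stability}
\label{sec:stab}

Throughout this section $P$ is as in Theorem \ref{thm:main}. In Section \ref{ssec:poly} we show that the degree bound propagates unchanged to every genus. In Section \ref{ssec:cut} we approximate $M(g,S)$ by spaces of lower genus. These two results are combined in Sections \ref{ssec:legs} and \ref{ssec:genus}.

\subsection{Polynomiality in every genus}
\label{ssec:poly}
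New legs can be distributed among the vertices of a graph in exponentially many ways. The next lemma says that in the homotopy colimit this is harmless, because the vertex set behaves like the connected graph itself. Let $I$ be the functor on $\G(g,S)$ which sends $G$ to the kernel of the augmentation $\Z[V(G)]\to\Z$.

\begin{lem}\label{lem:vertices}
For every functor $F$ from $\G(g,S)$ to abelian groups, $H_p(\G(g,S);F\otimes I^{\otimes r})=0$ for $p<r$.
\end{lem}
\begin{proof}
The values of $I$ are free. Resolving $F$ by sums of representables, we may therefore suppose that $F$ is represented by a graph $G$. The group in question is then the homology of the comma category $G\downarrow\G(g,S)$ with coefficients in $I^{\otimes r}$.

Orient the inner edges of $G$. Up to equivalence, the objects of this comma category are the $G_n$. A morphism $G_n\to G_{n'}$ is given, for each inner edge $e$, by a monotone map from the $n'(e)$ edges of $G_{n'}$ lying over $e$ to the $n(e)$ edges of $G_n$ lying over $e$. Sending $G_n$ to the forest $\phi=n^{-1}(0)$ is an opfibration onto the poset of forests of $G$. Its fibre over $\phi$ is a product of copies of $\Delta^{\op}$, one for each inner edge outside $\phi$.

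On this fibre $V$ is a multisimplicial set, to which each such edge contributes a copy of $\Delta^1$. So its realisation is the connected graph $G/\phi$ without its legs. By the Eilenberg--Zilber theorem, the homology of the fibre with coefficients in $I^{\otimes r}$ is $H_1(G/\phi)^{\otimes r}$, concentrated in degree $r$. The spectral sequence of the opfibration gives the result.
\end{proof}

\begin{proof}
(\emph{of Theorem \ref{thm:main}(\ref{main:poly})}).
For $A\subseteq A'\subseteq T$ define a functor on $\G(g,S)$ by
\[ F_{A,A'}(G)=\coprod_{\tau:A'\to V(G)}\ \prod_{v}P\big(H_v\sqcup(A\cap\tau^{-1}v)\big). \]
Thus the elements of $A$ are extra legs, and those of $A'\setminus A$ merely mark vertices. Capping turns a leg into a mark, and a mark can be forgotten. This gives a diagram indexed by the product of $|T|$ copies of
\[ \text{leg}\longrightarrow\text{mark}\longrightarrow\text{absent}. \]
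By Proposition \ref{prop:hocolim}, $\hocolim F_{A,A}\simeq M(g,S\sqcup A)$ compatibly with capping. So $\cre_TH_*(g,S)$ is the homology of $\G(g,S)$ with coefficients in the total fibre of the outer cube $A\mapsto C_*F_{A,A}$.

The fibre of a composite is an extension of the fibres of its two factors. Hence this total fibre is a finite iterated extension of the total fibres of the $2^{|T|}$ small cubes. Consider the small cube which uses the first arrow in the directions $U\subseteq T$, and the second in the remaining $r=|T|-|U|$ directions. Its total fibre is $D_U\otimes I^{\otimes r}$, where
\[ D_U(G)\simeq\bigoplus_{\tau:U\to V(G)}\ \bigotimes_v D_{v,\tau} \]
and $D_{v,\tau}$ is a complex of free groups with homology $\cre_{\tau^{-1}v}H_*(0,H_v)$. Any element of the non-empty set $H_v$ can serve here as the base leg.

By hypothesis and \eqref{eq:split}, $H_j(D_{v,\tau})=0$ unless $d(j)\geq|\tau^{-1}v|$. As $d$ is superadditive, $H_q(D_U)=0$ unless $d(q)\geq|U|$. By Lemma \ref{lem:vertices}, if $H_p(\G(g,S);H_q(D_U)\otimes I^{\otimes r})\neq0$ then also $p\geq r$, and so
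\[ d(p+q)\geq d(q)+p\geq|U|+r=|T|. \]
The result now follows from the hyperhomology spectral sequence.
\end{proof}

\subsection{Cutting edges}
\label{ssec:cut}
Write $S_p=S\sqcup\{a_1,b_1,\dots,a_p,b_p\}$. The spaces $M(g-p,S_p)$, taken to be empty for $p>g$, form an augmented semi-simplicial space. Its $j$-th face map, for $1\leq j\leq p$, glues $a_j$ to $b_j$ and renumbers the other pairs.

\begin{prop}\label{prop:ss}
There is a first quadrant spectral sequence with
\[ E^1_{p,q}=H_q(M(g-p,S_p)), \]
in which $d^1$ is the alternating sum of the face maps, and $E^\infty_{p,q}=0$ for $p+q<g$.
\end{prop}
\begin{proof}
Take the spectral sequence of the double complex $\Z[M(g-p,S_p)_m]$. It suffices to show that for fixed $m$ the homology in the $p$-direction vanishes for $p<g$.

Gluing all the pairs splits this complex as a sum over $\Gamma\in M(g,S)_m$. Since $\Gamma$ is rigid, its summand has as a basis the sequences of $p$ distinct inner edges of $\Gamma$, each with an orientation, whose removal leaves $\Gamma$ connected. The underlying sets of these sequences are the independent sets of a matroid of rank $g$, namely the cographic matroid of $\Gamma$ with each element doubled. The independence complex of a matroid of rank $g$ is shellable, and so Cohen--Macaulay, of dimension $g-1$ \cite{Bjorner}. The semi-simplicial set of ordered simplices of such a complex is $(g-2)$-connected \cite[Proposition 2.14]{RWW}. Our summand is its augmented chain complex shifted by one, and so has the required property.
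\end{proof}

\subsection{Independence of the legs}
\label{ssec:legs}
The following lemma converts the vanishing of one cross-effect into information about the one below it.

\begin{lem}\label{lem:slide}
If $T\neq\emptyset$ and $\cre_{T\sqcup\{a\}}H_i(g,S)=0$, then $\sigma$ vanishes on $\cre_TH_i(g,S)$.
\end{lem}
\begin{proof}
Let $x\in\cre_TH_i(g,S)$, choose $t\in T$, and let $x'$ be $x$ with the leg $t$ renamed $a$. By the identities of Section \ref{ssec:cross}, the class $\delta_t^ax-\iota_ax-\iota_tx'$ is killed by capping any leg in $T\sqcup\{a\}$. So it is zero, and applying $\gamma_{ab}\iota_b$ gives
\[ \gamma_{ab}\iota_b\delta^a_tx=\sigma x+\gamma_{ab}\iota_b\iota_tx'. \]
The first and last terms are each obtained from $x$ by attaching a tree with four legs. In both cases two of these are glued to the legs $0$ and $t$ of $x$, and the other two are named $0$ and $t$. Since $P(4)$ is connected these terms are equal, and so $\sigma x=0$.
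\end{proof}

\begin{prop}\label{prop:cross}
If $T\neq\emptyset$ and $g+|T|>d(i)+i$, then $\cre_TH_i(g,S)=0$.
\end{prop}
\begin{proof}
We argue for all $g$ and $S$ at once, by induction on $i$ and then by descending induction on $|T|$. Theorem \ref{thm:main}(\ref{main:poly}) deals with the case $|T|>d(i)$. So suppose $|T|\leq d(i)$, in which case $g>i$.

Consider the spectral sequence of Proposition \ref{prop:ss} for the set of legs $S\sqcup T$. The maps $\iota_t\kappa_t$ commute strictly with the face maps. So $\pi_T$ is an endomorphism of the spectral sequence, and it is idempotent on $E^1$. Its image is a direct summand with
\[ E^1_{p,q}=\cre_TH_q(g-p,S_p)\qquad\text{and}\qquad E^\infty_{0,i}=0. \]
The differentials into position $(0,i)$ come from the positions $(p,q)$ with $p\geq1$ and $q=i-p+1$. For $p\geq2$ one has $d(q)<d(i)$, and so $g-p+|T|>d(q)+q$. These terms vanish by the induction on $i$. Hence
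\[ \gamma_{ab}:\cre_TH_i(g-1,S\sqcup\{a,b\})\longrightarrow\cre_TH_i(g,S) \]
is surjective.

By the descending induction, $\cre_{T\sqcup U}H_i(g-1,S)=0$ for all non-empty $U$. So by \eqref{eq:split}, the domain of this surjection is the image of $\cre_TH_i(g-1,S)$ under $\iota_b\iota_a$. Thus $\sigma:\cre_TH_i(g-1,S)\to\cre_TH_i(g,S)$ is surjective. It is also zero by Lemma \ref{lem:slide}.
\end{proof}

Since capping is split surjective, Theorem \ref{thm:main}(\ref{main:legs}) is the case $|T|=1$.

\subsection{Independence of the genus}
\label{ssec:genus}

\begin{proof}
(\emph{of Theorem \ref{thm:main}(\ref{main:genus})}).
Put $h(i)=d(i)+i$, so that $h(i)\geq h(q)+2(i-q)$ for $q\leq i$. We show by induction on $i$ that $\sigma:H_i(M(g-1,S))\to H_i(M(g,S))$ is surjective for $g\geq h(i)+1$ and injective for $g\geq h(i)+2$.

In the spectral sequence of Proposition \ref{prop:ss}, inserting legs identifies $H_q(M(g-p,S))$ with $E^1_{p,q}$ when $g-p\geq h(q)$, by part (\ref{main:legs}). Every face map out of this group then becomes $\sigma$. So $d^1$ on it is $\sigma$ for $p$ odd and zero for $p$ even. By the inductive hypothesis,
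\begin{equation}\label{eq:E2}
E^2_{p,q}=0\qquad\text{if } q<i\text{ and }g-p\geq h(q)+1.
\end{equation}

Let $g\geq h(i)+1$. Then $E^\infty_{0,i}=0$, and \eqref{eq:E2} applies at all the positions $(p,i-p+1)$ with $p\geq2$. Hence $E^2_{0,i}$, which is the cokernel of $\sigma$, vanishes.

Let $g\geq h(i)+2$. Then $E^\infty_{1,i}=0$, and \eqref{eq:E2} applies at all the positions $(p,i-p+2)$ with $p\geq3$. Hence $E^2_{1,i}=0$. As $d^1$ vanishes on $E^1_{2,i}$, this group is the kernel of $\sigma$.
\end{proof}

\section{Stable homology via cobordisms}
\label{sec:stable}

In Section \ref{ssec:cob} we identify the stable homology with that of the loop space of a symmetric monoidal category of graphs, with spectrum $\bK(P)$. To compute this spectrum we introduce a spectrum $\bV(P)$ which records only the vertices of a graph, together with natural maps
\[ \Sigma^{-1}\bK(P)\longrightarrow\bV(P)\longleftarrow\Sigma^\infty B(P)_+. \]
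In Sections \ref{ssec:vertices} and \ref{ssec:closed} we show that the cofibres of these maps do not depend on $P$. This reduces the computation to the case of $\Com$, which is treated in Section \ref{ssec:final}.

We write $K(\ca A)$ for the connective spectrum obtained by group completing the $E_\infty$-space $B\ca A$ of a symmetric monoidal category $\ca A$. Group completion commutes with geometric realisation. When $\ca A$ is the free symmetric monoidal groupoid on a groupoid $Y$, the Barratt--Priddy--Quillen theorem gives $K(\ca A)\simeq\Sigma^\infty BY_+$ \cite{Segal}. Our diagrams of groupoids commute up to the canonical isomorphisms for gluing and substitution of graphs. They are thus pseudofunctors, and give diagrams in the $\infty$-category of spectra.

\subsection{Cobordisms with positive boundary}
\label{ssec:cob}

\begin{const}
Let $P=F(X\sqcup\{u\})$. The objects of the category $\ca C(P)$ are finite sets. A morphism $S\to T$ is an $(X\sqcup\{u\})$-graph with \emph{inputs} $S$ and \emph{outputs} $T$ as its legs, each of whose components has an output. Composition is gluing, and the tensor product is disjoint union. A strand with two outputs is called an \emph{arc}. For a resolved operad $P$ this gives a simplicial symmetric monoidal category $\ca C(P)$, and we put $\bK(P)=K(\ca C(P))$.
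\end{const}

The morphism $u:\emptyset\to\{0\}$ shows that $B\ca C(P)$ is connected, and so $B\ca C(P)\simeq\Omega^\infty\bK(P)$.

Given a morphism $\Gamma$, form a graph $\Gamma^+$ by deleting the edges which carry inputs, and joining all the remaining outputs at a new vertex $\rho$. This graph is connected. The \emph{size} of $\Gamma$ is the number of edges of $\Gamma^+$. It is additive under disjoint union, and is zero exactly when $\Gamma$ is a bijection. Let $\Lambda(\Gamma)$ be the poset of connected subgraphs of $\Gamma^+$ containing $\rho$.

\begin{lem}\label{lem:factor}
The groupoid of factorisations $\Gamma=\Gamma''\circ\Gamma'$ is equivalent to the set of elements of $\Lambda(\Gamma)$. A factorisation corresponds to $U=(\Gamma'')^+$, and then $(\Gamma')^+=\Gamma^+/U$.
\end{lem}
\begin{proof}
Since $\Gamma''$ has no strand with two inputs, gluing gives a bijection between the edges of $\Gamma^+$ and those of $(\Gamma'')^+$ together with those of $(\Gamma')^+$. This identifies $(\Gamma'')^+$ with a subgraph $U$ whose quotient is $(\Gamma')^+$.

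Conversely let $U$ be given. Cut $\Gamma$ next to each end of an edge not in $U$, whenever that end is an output or is at a vertex of $U$. Let $\Gamma''$ be the part containing $U$ and the outputs, and let $\Gamma'$ be the rest. Each component of $\Gamma''$ has an output because $U$ is connected. Each component of $\Gamma'$ ends at a cut because each component of $\Gamma$ has an output. The two constructions are mutually inverse. As the cuts are indexed by ends of edges of the rigid graph $\Gamma$, a factorisation has no non-trivial automorphisms.
\end{proof}

Thus size is additive under composition, and every morphism is a composite of bijections and morphisms of size one. A morphism of size one is the disjoint union of a bijection with either an arc or a corolla with one output.

\begin{prop}\label{prop:completion}
For $P$ as in Theorem \ref{thm:main}, regarding morphisms as paths gives a homology equivalence
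\[ \Z\times\hocolim_{g\to\infty}M(g,\{0\})\longrightarrow\Omega B\ca C(P). \]
\end{prop}
\begin{proof}
We use the following form of the group completion theorem \cite{Tillmann}, \cite[Proposition 7.1]{GMTW}. If $F$ is a contravariant functor from a simplicial category $\ca C$ to spaces, and all morphisms act by homology equivalences, then each $F(S)$ maps by a homology equivalence to the homotopy fibre of $\hocolim F\to B\ca C$.

One has $\ca C(P)(S,\{0\})=\coprod_gM(g,S\sqcup\{0\})$, and $\sigma$ is postcomposition with an endomorphism of $\{0\}$. Let $F(S)$ be the telescope of $\sigma$. Then $F$ is a telescope of representable functors, so $\hocolim F$ is contractible, and $F(\emptyset)$ is the domain in the statement.

It remains to see that morphisms of size one act by homology equivalences. An arc acts by $\gamma_{ab}$, and $\gamma_{ab}\iota_b\iota_a=\sigma$. A corolla acts by grafting on a leg $t$, and this followed by capping all the new legs is homotopic to $\kappa_t$. In both cases parts (\ref{main:legs}) and (\ref{main:genus}) of Theorem \ref{thm:main} give the result.
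\end{proof}

\subsection{Counting vertices}
\label{ssec:vertices}
Let $P=F(X\sqcup\{u\})$, and let $\ca V(P)$ be the symmetric monoidal groupoid of finite sets labelled by $X$. A morphism of such operads which fixes $u$ acts on $\ca V$. It replaces an element labelled $x$ by the vertices, other than those labelled $u$, of the tree to which $x$ is sent. Put
\[ \bV(P)=K(\ca V(P))\simeq\Sigma^\infty X_+. \]
Let $N_n$ be the groupoid of chains $S_0\to\dots\to S_n$ in $\ca C(P)$, so that $\bK(P)$ is the realisation of $[n]\mapsto K(N_n)$. Taking the vertices not labelled $u$ in each of the $n$ layers gives a simplicial map $N_n\to\ca V(P)^n$ to the bar construction. This induces a natural map $\nu:\bK(P)\to\Sigma\bV(P)$. For a resolved operad, $\bV$ and $\nu$ are defined by realisation.

\begin{prop}\label{prop:cofibre}
For resolved $P$ there is a natural cofibre sequence
\[ \bK(F(\{u\}))\longrightarrow\bK(P)\xrightarrow{\ \nu\ }\Sigma\bV(P). \]
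\end{prop}
\begin{proof}
The composite is naturally null because $\bV(F(\{u\}))=0$. So it suffices to treat $P=F(X\sqcup\{u\})$. Call a chain \emph{connected} when its composite graph is. Then $N_n$ is the free symmetric monoidal groupoid on the connected chains. Let $N'_n\subseteq N_n$ consist of the chains whose composite has no inner edge. We first show that this inclusion gives an equivalence on realisations of spectra.

Filter both simplicial groupoids by the largest size of a component of the composite. Inner faces do not change the composite. By Lemma \ref{lem:factor}, an outer face sends a connected chain to a sum of connected chains of smaller size, unless the discarded layer is a bijection. By the same lemma, the chains with composite $\Gamma$ correspond to the sequences
\[ \Gamma^+=U_0\supseteq U_1\supseteq\dots\supseteq U_n=\{\rho\} \]
in $\Lambda(\Gamma)$. So for $s\geq1$, the $s$-th filtration quotient of $\bK(P)$ is
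\[ \bigvee_\Gamma\ \Sigma^\infty Z(\Gamma)_{h\Aut\Gamma}. \]
Here $\Gamma$ runs over the connected morphisms of size $s$, up to isomorphism in the arrow category. The space $Z(\Gamma)$ is the nerve of $\Lambda(\Gamma)$ modulo the simplices which miss the top or the bottom element. It is the double suspension of the nerve of the proper part $\Lambda(\Gamma)\setminus\{\{\rho\},\Gamma^+\}$.

Suppose $\Gamma$ has an inner edge. Then the subgraph $U_*$ formed by the edges at $\rho$ is in the proper part. For any $U$ in the proper part, let $r(U)$ be the subgraph formed by its edges at $\rho$, of which there is at least one. The inequalities $U\supseteq r(U)\subseteq U_*$ contract the proper part, and so $Z(\Gamma)$ is contractible. The remaining summands are those belonging to $N'$, and the two filtrations agree for $s=0$. So we may replace $N$ by $N'$, and likewise for $F(\{u\})$.

The connected graphs without inner edges are the strands and the corollas. Hence the cofibre of $\bK(F(\{u\}))\to\bK(P)$ is $\bigvee_{x\in X}\Sigma^\infty W_x$, where the non-base $n$-simplices of $W_x$ are the chains whose composite is a corolla labelled $x$. These are the sequences of subsets
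\[ L_x\supseteq U_0\supseteq\dots\supseteq U_n=\emptyset\qquad\text{with }U_0\neq\emptyset, \]
where $U_0$ is the set of outputs. A face omits a term, and gives the base point if the result is not of this form. So $W_x$ is the suspension of $D_+$, where $D$ is the nerve of the poset of non-empty subsets of $L_x$. The map $\nu$ records the layer in which the vertex occurs, and so on this summand it is the suspension of $D_+\to S^0$. Since $D$ is contractible, this is an equivalence.
\end{proof}

\subsection{The space $B(P)$}
\label{ssec:closed}
Capping a leg of a tree adds only a vertex labelled $u$. So taking the other vertices gives a functor from the category of simplices of $[k]\mapsto P_m([k])$ to $\ca V(P_m)$. This induces a natural map
\[ \beta:\Sigma^\infty B(P)_+\longrightarrow\bV(P). \]
The homology of $\bV(P_m)$ is $\Z[X_m]$, concentrated in degree zero. Hence the chains on $\bV(P)$ are given by the simplicial abelian group $\Z[X_\bullet]$, and the map of chains induced by $\beta$ is determined by its effect on $H_0$ in each degree $m$. It sends a tree in $P_m([0])$ to the sum of its labels in $X_m$.

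\begin{prop}\label{prop:beta}
A morphism $P\to P'$ of resolved, reduced, connected cyclic operads which fixes $u$ induces an equivalence between the cofibres of $\beta$.
\end{prop}

The proof uses an exact sequence of the kind which describes the cotangent complex of an operad \cite{HH}. Let $N$ assign a simplicial abelian group to each non-empty finite set, contravariantly in injections. Denote by $\Tot N$ the total complex of the semi-simplicial object $[k]\mapsto N([k])$, $k\geq0$. Thus $\Tot\Z P$ is the chain complex of $B(P)$.

Let $\ca O\subseteq\ca C(P)$ be the subcategory of non-empty sets and those graphs whose components are trees with one output. For $A\in\ca O$ put $R_A(S)=\Z[\ca O(S,A)]$, with injections acting by capping.

\begin{lem}\label{lem:free}
If $P$ is reduced and connected, then the augmentation $\Tot R_A\to\Z$ is a quasi-isomorphism. More generally, let $N$ be a simplicial right $\ca O$-module which in each degree $m$ is a sum of representable $\ca O_m$-modules. Then $\Tot N\to N\otimes_{\ca O}\Z$ is a quasi-isomorphism.
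\end{lem}
\begin{proof}
Capping all inputs augments the semi-simplicial space $[k]\mapsto\ca O([k],A)$ over the contractible space $P(1)^A$. Choose $a\in A$, graft $\mu$ on the output $a$, and number the new input $0$. On each homology group this is an extra degeneracy, which proves the first statement.

The second map is obtained by applying $N\otimes_{\ca O}(-)$ to the first, which is natural in $A$. As $N$ is degreewise a sum of representables, this tensor product is quasi-isomorphic to the two-sided bar construction. The bar construction preserves objectwise quasi-isomorphisms, since the values of $N$ and of $\Z[\ca O]$ are free abelian.
\end{proof}

\begin{proof}
(\emph{of Proposition \ref{prop:beta}}).
The spectra involved are connective, so it suffices to work with chains. Regard a tree $t\in P_m(S)$ as a contractible cell complex whose $0$-cells are its vertices and its legs. Summing the augmented cellular cochain complexes over all $t$ gives an exact sequence
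\[ 0\longrightarrow\Z P\longrightarrow C^0\longrightarrow C^1\longrightarrow0. \]
It is natural under capping, which turns a leg into a vertex labelled $u$. It is also natural under substitution, where a vertex is sent to the sum of the vertices which replace it, and legs and oriented edges are sent to their images. Indeed, in the coboundary of such a sum the new inner edges cancel.

The vertices labelled $u$ span a subobject $R_1\subseteq C^0$. It meets the image of $\Z P$ in zero, because every tree has a leg. Dividing by it gives an exact sequence
\begin{equation}\label{eq:exact}
0\longrightarrow\Z P\longrightarrow L\oplus J\longrightarrow C^1/R_1\longrightarrow0.
\end{equation}
Here $L$ is spanned by the trees with a marked vertex labelled in $X$. The summand $J$ is spanned by the trees with a marked leg, and capping the marked leg gives zero. We apply $\Tot$ to the last three objects in turn.

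Cutting around the marked vertex shows that in degree $m$, $L$ is the $\ca O_m$-module $\bigoplus_{x\in X_m}R_{L_x}$. By Lemma \ref{lem:free}, $\Tot L\to\Z[X_\bullet]$ is a quasi-isomorphism. Its composite with $\Tot\Z P\to\Tot L$ is the map of chains induced by $\beta$.

The complex $\Tot J$ is acyclic. To see this, graft $\mu$ on the marked leg, keep one of the two new legs marked, and number the other $0$. On each homology group this is an extra degeneracy, for the augmentation to zero.

Cutting along an oriented edge identifies $C^1$ with the coinvariants of the action of $\Sigma_2$ on $R_2$, twisted by the sign. This action permutes a basis freely, since $S\neq\emptyset$. By Lemma \ref{lem:free}, $P\to P'$ induces quasi-isomorphisms on $\Tot R_1$ and $\Tot R_2$. It therefore does so on $\Tot C^1$ and on $\Tot(C^1/R_1)$.

By \eqref{eq:exact}, this last complex is naturally equivalent to the chains on the cofibre of $\beta$.
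\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{ssec:final}
The two morphisms $u$ and $c=\sigma u$ from $\emptyset$ to $\{0\}$ form a loop in $B\ca C(P)$, and so give a map $\ell:\Sigma^\infty S^1\to\bK(P)$. We use Galatius's theorem \cite{Galatius} in the following form: the inclusion $\Sigma_n\to\Aut(F_n)$ which permutes the generators is an isomorphism on $H_i$ when $n$ is large compared with $i$.

\begin{lem}\label{lem:com}
For the resolution of $\Com$, the map $\ell$ is an equivalence.
\end{lem}
\begin{proof}
We must show that the infinite loop map $QS^0\to\Omega B\ca C$ determined by $\ell$ is an equivalence. It is bijective on components by Proposition \ref{prop:completion}. Its restriction along $B\Sigma_n\to Q_nS^0$ is the family of loops given by the $\Sigma_n$-equivariant pair of morphisms $c^{\otimes n},u^{\otimes n}:\emptyset\to\{1,\dots,n\}$.

The genus zero component of $\ca C(\{1,\dots,n\},\{0\})$ is contractible, and so has a homotopy $\Sigma_n$-fixed point $\mu_n$. Postcomposing both morphisms with $\mu_n$ does not change the homotopy class of the family of loops. The family $\mu_nu^{\otimes n}$ lies in the contractible space $M(0,\{0\})$. The family $\mu_nc^{\otimes n}$ is the map $B\Sigma_n\to M(n,\{0\})\simeq B\Aut(F_n)$ which permutes the generators. So the square
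\[ \begin{array}{ccc} B\Sigma_n&\longrightarrow&B\Aut(F_n)\\ \downarrow&&\downarrow\\ Q_nS^0&\longrightarrow&\Omega_nB\ca C\end{array} \]
commutes up to homotopy, where the subscripts in the bottom row denote components.

For $n$ large compared with $i$, the left map is an isomorphism on $H_i$ by the Barratt--Priddy--Quillen theorem and stability for the symmetric groups. The top map is one by Galatius's theorem, and the right map by Proposition \ref{prop:completion} and Theorem \ref{thm:main}(\ref{main:genus}). Hence so is the bottom map. By translation this holds on all components, and a homology equivalence of infinite loop spaces is an equivalence.
\end{proof}

\begin{thm}\label{thm:spectrum}
For every reduced connected cyclic operad $P$, one has $\bK(P)\simeq\Sigma\Sigma^\infty B(P)_+$.
\end{thm}
\begin{proof}
Resolve the morphism $P\to\Com$. The space $B(\Com)$ is contractible. Hence Propositions \ref{prop:cofibre} and \ref{prop:beta} give
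\[ \fib\big(\bK(P)\to\bK(\Com)\big)\;\simeq\;\Sigma\fib\big(\bV(P)\to\bV(\Com)\big)\;\simeq\;\Sigma\Sigma^\infty B(P), \]
where $B(P)$ is based at $u$. The homotopy class of $\ell$ is natural in $P$. So by Lemma \ref{lem:com} it provides a section of $\bK(P)\to\bK(\Com)\simeq\Sigma^\infty S^1$. Thus
\[ \bK(P)\simeq\Sigma^\infty S^1\vee\Sigma\Sigma^\infty B(P)\simeq\Sigma\Sigma^\infty B(P)_+.\qedhere \]
\end{proof}

\begin{proof}
(\emph{of Theorem \ref{thm:main}}).
Only part (\ref{main:stable}) remains. Capping commutes with $\sigma$, so by part (\ref{main:legs}) we may take $S=\{0\}$. By Theorem \ref{thm:spectrum}, $\Omega B\ca C(P)\simeq Q(B(P)_+)$. The required map is the restriction of the homology equivalence of Proposition \ref{prop:completion} to one component.
\end{proof}

\end{document}
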